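\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\1}{\mathbf 1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}

\title[Chowla's conjecture for products of quadratic forms]{Chowla's conjecture for products of quadratic forms in three or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Chowla's conjecture for products of arbitrarily many quadratic forms in $n\ge3$ variables, provided that some simple factor is nondegenerate and, if $n\le5$, has a nontrivial rational zero. In particular, three variables suffice however large the degree is. We model the averages on adelic space and use hyperfiniteness to cut that space into finite configurations on which all factors but one have small entropy. Repeating this reduction leads to a polynomial progression, where the Gowers uniformity of the Liouville function applies.
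\end{abstract}

\maketitle

\section{Introduction}

The Liouville function $\lambda$ equals $1$ or $-1$ at a positive integer according as the number of its prime factors, with multiplicity, is even or odd. Put $\lambda(-m)=\lambda(m)$ and $\lambda(0)=0$. The following is the usual multivariate form of a conjecture of Chowla \cite{Cho}.

\begin{conj}[Chowla]
If $F\in\Z[x_1,\dots,x_n]$ is not a constant multiple of a square, then
\[
\sum_{1\le x_1,\dots,x_n\le X}\lambda(F(x))=o(X^n).
\]
\end{conj}

Most of what is known concerns products of linear polynomials. In one variable, the logarithmically averaged statement was proved for two factors in \cite{Tao16} and for an odd number of factors in \cite{TT18}. The preprint \cite{OAI} treats two factors with ordinary averages. Products of pairwise non-proportional linear forms in several variables are covered by the work of Green, Tao and Ziegler \cite{GT10,GT12,GTZ}. For $\prod_j(x_1+a_jx_2)$ with an odd number of factors, Huo, Lian and Ouyang \cite{HLO} recently obtained cancellation over rectangles of arbitrary shape.

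Much less is known when $F$ does not split. Helfgott \cite{Hel} settled binary cubic forms. Frantzikinakis and Host \cite[Theorem 2.6]{FH} treated one binary quadratic form of a special type multiplied by linear forms, and asked in their Problem 2 about products of irreducible quadratic forms. Sun \cite{Sun} extended their method to other number fields. The circle method handles a smooth form of degree $d$ in more than $2^d(d-1)$ variables \cite{DS}; see also \cite{WY}. For a system of $k$ quadratic forms, however, it needs a number of variables that grows with $k$; compare \cite{RM}.

We show that any number of quadratic factors can be handled in as few as three variables. Call a quadratic form $Q_0$ over $\Q$ in $n\ge3$ variables \emph{admissible} if it is nondegenerate and, in case $n\le5$, isotropic over $\Q$.

\begin{theorem}\label{thm:chowla}
Let $Q_0$ be an admissible integral quadratic form. Let each of $F_1,\dots,F_k\in\Z[x_1,\dots,x_n]$ be either a quadratic form not proportional to $Q_0$, or a polynomial of any degree in $n-1$ rational linear forms, which may depend on the factor. Then
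\[
\lim_{X\to\infty}\frac1{X^n}\sum_{1\le x_1,\dots,x_n\le X}\lambda\bigl(Q_0(x)F_1(x)\cdots F_k(x)\bigr)=0 .
\]
\end{theorem}

For example, the conjecture holds for
\[
(b^2-4ac)(a^2+b^2+c^2)(a^2+2b^2+3c^2)(a^5+2b^5+1).
\]
If $Q_1,\dots,Q_k$ are admissible and pairwise non-proportional, then Theorem \ref{thm:chowla} applies to every nonempty subproduct. Hence each of the $2^k$ sign patterns of $(\lambda(Q_1(x)),\dots,\lambda(Q_k(x)))$ has density $2^{-k}$.

The proof uses only one property of $\lambda$. Call $g:\Z\to[-1,1]$ \emph{uniform} if, for all $s\ge2$ and $A>0$,
\begin{equation}\label{eq:uniform}
\|g\1_I\|_{U^s}^{2^s}\ll_{s,A}N^{s+1}(\log N)^{-A}\quad\text{for all $N\ge2$ and intervals } I\subset[-N,N].
\end{equation}
Here $\|\varphi\|_{U^s}^{2^s}=\sum_{t\in\Z,\,h\in\Z^s}\Delta_h\varphi(t)$ and $\Delta_h\varphi(t)=\prod_{\omega\in\{0,1\}^s}\varphi(t+\omega\cdot h)$. The Liouville and M\"obius functions are uniform by a theorem of Leng \cite{Leng}, which uses the inverse theorem of \cite{LSS}. The bound for $I=[1,N]$ is stated in \cite[Proposition 4.1 and Remark 4.2]{MTW}, and other intervals follow by the triangle inequality.

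\begin{theorem}\label{thm:main}
Let $Q_0$ be an admissible integral quadratic form and let $g$ be uniform. For each $1\le j\le k$, fix either a rational quadratic form $Q_j$ not proportional to $Q_0$, or a primitive vector $r_j\in\Z^n$. Let $\mathcal K\subset\R^n$ be compact and convex, and let $\Lambda$ be a coset of a finite index subgroup of $\Z^n$. Then
\[
\lim_{X\to\infty}\frac1{X^n}\sup_{f_1,\dots,f_k}\Bigl|\sum_{x\in\Lambda\cap X\mathcal K}g(Q_0(x))\prod_{j=1}^kf_j(x)\Bigr|=0 .
\]
Here $f_j:\Z^n\to[-1,1]$ ranges over all functions of $Q_j(x)$ in the first case, and over all functions with $f_j(x+r_j)=f_j(x)$ in the second.
\end{theorem}

Theorem \ref{thm:chowla} is the case $g=\lambda$, $f_j=\lambda\circ F_j$. The method gives no rate of convergence. It does not reach $n\le2$, or anisotropic $Q_0$ with $n\le5$. Our regions are dilates of a fixed body, so the thin rectangles of \cite{HLO} are not covered either.

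The starting point is a count used in \cite{HLO}: for linear forms, a family of $H^2$ products depends on only $O(H)$ signs. That count comes from commuting translations. Quadratic forms are invariant under rotations instead, and the rotations of different forms do not commute. We show that suitable families of rotations nevertheless generate hyperfinite relations on adelic space, which gives a substitute for the count. We exploit it as in the proof that Chowla's conjecture implies Sarnak's \cite{Sar,Tao12}. The resulting induction plays the role of Bergelson's PET induction \cite{Ber}.

We write $[N]=\{1,\dots,N\}$, and $\E$ denotes an average or an expectation. For a quadratic form $Q$, put $B_Q(x,x')=Q(x+x')-Q(x)-Q(x')$. Forms and subspaces are rational. The proof has four steps.

\medskip
\noindent\textbf{Step 1: Two families with additive structure.}
Correlations along $Q+cz^2$, where $z=0$ is tangent to $Q=0$, reduce to polynomial progressions. So do correlations along forms with a common binary summand (Section \ref{sec:poly}).

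\medskip
\noindent\textbf{Step 2: An entropy estimate.}
Suppose that $f$ is invariant under a group $S$ and $f_j$ under $T_j$, all inside a group $\Gamma$. If the $\Gamma$-translates of $f$ behave independently, and there are finite configurations in which the $T_j$-orbits are not much shorter than the $S$-orbits, then $ff_1\cdots f_k$ has mean zero (Section \ref{sec:entropy}).

\medskip
\noindent\textbf{Step 3: Finite configurations.}
If denominators are restricted to primes up to $P$, the relevant orbits have $2^{(1+o(1))\log\log P}$ points in a compact adelic set. Hyperfiniteness then supplies the configurations (Section \ref{sec:config}).

\medskip
\noindent\textbf{Step 4: Increasing the order of contact.}
Steps 2 and 3 replace the given forms by translates of $Q_0$ under $\Gamma$. For isotropic $Q_0$, successive choices of $\Gamma$ make the quadrics share a point, then a tangent hyperplane, and finally lie in a pencil $Q+cz^2$. For definite $Q_0$ we arrive at the second family of Step 1 (Sections \ref{sec:contact} and \ref{sec:completion}).

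\section{Preliminaries on adelic space and quadratic forms}

\subsection{An adelic model for the averages}

Let $\A=\R\times\A_f$ be the ring of adeles of $\Q$, and let $\nu$ be the Haar measure on $\A^n$ with $\nu([0,1]^n\times\widehat\Z^n)=1$. The group $\GL_n(\Q)$ preserves $\nu$ and acts freely outside a null set. The embedding
\[
\iota_X:\Q^n\to\A^n,\qquad \iota_X(x)=(x/X,x),
\]
commutes with this action.

A \emph{cell} is a set $\mathcal K\times\overline\Lambda$, where $\mathcal K\subset\R^n$ is compact and convex and $\overline\Lambda$ is the closure in $\A_f^n$ of a coset $\Lambda$ of a full lattice in $\Q^n$. A \emph{step function} is a finite real linear combination of indicators of cells. Step functions are dense in $L^1(\nu)$. They are stable under products, absolute values and the action of $\GL_n(\Q)$. Counting lattice points gives
\begin{equation}\label{eq:count}
X^{-n}\sum_{x\in\Q^n}\varphi(\iota_Xx)\longrightarrow\int\varphi\,d\nu
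\end{equation}
for every step function $\varphi$.

A bounded function $f$ on $\Q^n$ is \emph{null} if $\sum_x\varphi(\iota_Xx)f(x)=o(X^n)$ for every step function $\varphi$. If $f$ is null, so is $f\circ\gamma$ for every $\gamma\in\GL_n(\Q)$.

\subsection{One-parameter groups}

We use subgroups of $\SL_n(\Q)$ which, in suitable rational coordinates, take one of the following forms. The letter $u$ stands for the remaining coordinates.
\begin{itemize}
\item A \emph{transvection group}: $(s,z,u)\mapsto(s+\tau z,z,u)$, with $\tau\in\Q$.
\item An \emph{Eichler group with linear form $z$}:
\[
(s,y,z,u)\mapsto(s-2\tau y-\tau^2z,\;y+\tau z,\;z,\;u),\qquad\tau\in\Q .
\]
\item A \emph{nonsplit torus}: $(\xi,u)\mapsto(t\xi,u)$, where $\xi$ lies in a quadratic field $K$ and $t\in K$ has norm $1$. It is \emph{imaginary} if $K$ is.
\item A \emph{split torus}: $(\xi_1,\xi_2,u)\mapsto(t\xi_1,t^{-1}\xi_2,u)$, with $t\in\Q^\times$.
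\end{itemize}
A torus meets a transvection group or an Eichler group trivially, because the latter two are unipotent.

Let $Q$ be nondegenerate in $n\ge3$ variables. If $Q$ is nondegenerate on a plane $V$, the \emph{rotation group} of $(Q,V)$ is $\SO(Q|_V)$, extended by the identity on $V^\perp$. It is a split torus if $Q|_V$ is isotropic and a nonsplit torus otherwise. It is imaginary if $Q|_V$ is definite. For each of its elements $\gamma\ne1$, the map $\gamma-1$ has image $V$ and kernel $V^\perp$.

\begin{lem}\label{lem:eichler}
Let $e\neq0$ satisfy $Q(e)=0$, and put $z=B_Q(e,\cdot)$. Let $v\in\ker z$ satisfy $Q(v)\ne0$, and put $V=\Q e+\Q v$. For $\gamma\in\SL_n(\Q)$ preserving $Q$, the following are equivalent:
\begin{enumerate}
\item $(\gamma-1)\Q^n\subset V$;
\item $\gamma$ fixes $V^\perp$ pointwise;
\item $\gamma=E_Q(\tau)$ for some $\tau\in\Q$, where
\begin{equation}\label{eq:eichler}
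E_Q(\tau)x=x+\tau z(x)v-\bigl(\tau B_Q(v,x)+\tau^2Q(v)z(x)\bigr)e .
\end{equation}
\end{enumerate}
The maps $E_Q(\tau)$ preserve $Q$ and form an Eichler group with linear form $z$.
\end{lem}

\begin{proof}
Choose an isotropic $e'\perp v$ with $z(e')=1$, and write $x=Q(v)se+yv+ze'+u$ with $u\perp e,v,e'$. Then
\begin{equation}\label{eq:normal}
Q(x)=Q(v)(sz+y^2)+Q(u),
\end{equation}
and $E_Q(\tau)$ takes the standard form above. This proves the last assertion.

For an isometry, $\ker(\gamma-1)$ is the orthogonal complement of $(\gamma-1)\Q^n$. So (1) and (2) are equivalent, and (3) implies both. Assume (1) and (2). Then $\gamma e=e$, and $\det\gamma=1$ gives $\gamma v\in v+\Q e$. After composing with some $E_Q(\tau)$, we may suppose that $\gamma$ fixes $V^\perp+\Q v=\ker z$ pointwise. Then $\gamma x=x+cz(x)e$ for some $c$. Since $Q\circ\gamma=Q+cz^2$, we have $c=0$.
\end{proof}

We also use Hilbert's irreducibility theorem in the following form \cite[\S3.4]{Ser}. If a polynomial in $\Q[t_1,\dots,t_d]$ is not a square in that ring, then the points of $\Z^d$ at which its value is a rational square, zero included, have density zero.

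\subsection{Hyperfinite relations}

A Borel equivalence relation on $\A^n$ is \emph{hyperfinite} if, outside an invariant null set, it is an increasing union of Borel equivalence relations with finite classes. This property passes to Borel subrelations. We need two standard facts.
\begin{itemize}
\item The orbit relation of an amenable nonsingular action of a countable group is hyperfinite \cite{CFW}. This includes all nonsingular actions of countable solvable groups \cite{OW}.
\item If $G$ is locally compact and second countable and $H$ is a closed amenable subgroup, then every discrete subgroup of $G$ acts amenably on $G/H$ \cite[\S4.3]{Zim}.
\end{itemize}
For $\Gamma\le\SL_n(\Q)$ and a set of primes $\cP$, let $\Gamma(\cP)$ consist of the elements of $\Gamma$ whose entries are integral at every prime outside $\cP$. For a subspace $W\subset\Q^n$ of codimension two, put
\[
G_W=\{\gamma\in\SL_n(\Q):\gamma w=w\text{ for all }w\in W\}.
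\]
This group contains a copy of $\SL_2(\Q)$ and is not amenable.

\begin{lem}\label{lem:hyperfinite}
If $\cP$ is finite, the orbit relation of $G_W(\cP)$ on $\A^n$ is hyperfinite.
\end{lem}

\begin{proof}
Put $\mathbf k=\R\times\prod_{p\in\cP}\Q_p$, and let $G$ be the subgroup of $\SL_n(\mathbf k)$ fixing $W$ pointwise. Then $G_W(\cP)$ is discrete in $G$. The vectors of $\mathbf k^n$ that lie outside the span of $W$ at every place form one conull $G$-orbit. At each place, the stabilizer of such a vector consists of the transvections fixing a given hyperplane, so it is abelian. By the two facts above, the orbit relation of $G_W(\cP)$ on $\mathbf k^n$ is hyperfinite. The action on $\mathbf k^n$ is free almost everywhere. Hence the projection $\A^n\to\mathbf k^n$ is injective on almost every orbit, and the finite subrelations lift.
\end{proof}

\section{Two estimates from polynomial progressions}\label{sec:poly}

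Let $\cU$ be the set of $g:\Q\to[-1,1]$ such that the function $t\mapsto g(\alpha t)$ on $\Z$ is uniform for every $\alpha\in\Q^\times$. This class is stable under dilation, so a form inside a function of $\cU$ may be rescaled freely.

A uniform function $g$ on $\Z$, extended by zero, belongs to $\cU$. Indeed, $g\1_{a\Z}$ is an average of modulations of $g$, and the $U^s$ norms with $s\ge2$ are unchanged by modulation and by dilation of the support.

We use the following special case of a theorem of Kravitz, Kuca and Leng \cite[Theorem 1.6]{KKL}. Fix $C\geq1$ and quadratic polynomials $\mathbf p_1,\dots,\mathbf p_k\in\Z^D[z]$ with distinct nonzero leading coefficients $\beta_i$. There are $r$ and $C'$ with the following property. Let $C'\delta^{-C'}\le K\le C\sqrt N$, and let $G_0,\dots,G_k:\Z^D\to[-1,1]$ be supported on $[N]^D$. If
\[
\Bigl|\sum_x\E_{z\in[K]}G_0(x)\prod_{i=1}^kG_i(x+\mathbf p_i(z))\Bigr|\ge\delta N^D,
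\]
then
\begin{equation}\label{eq:KKL}
\E\sum_x\Delta_{(h_1,\dots,h_r)}G_0(x)\ge\delta^{C'}N^D/C' .
\end{equation}
Here $h_1,\dots,h_r$ are independent, and each is the difference of two independent uniform elements of one of the sets $\beta_i\cdot\{-K^2,\dots,K^2\}$.

\begin{lem}\label{lem:progression}
Fix $C,q,k\ge1$ and integral quadratic forms $R_0,\dots,R_k$ in $d$ variables, with $R_i\ne R_0$ for $i\ge1$. Let $g_0\in\cU$, let $g_1,\dots,g_k$ take values in $[-1,1]$, and put $g_i^*=g_i\1_{[-CX^2,CX^2]}$. Let $\Omega\subset\Z^d$ be the intersection of a coset of $q\Z^d$ with a convex subset of $[-CX,CX]^d$. Then
\[
\sum_{u\in\Omega}\sum_{t\in\Z}\prod_{i=0}^kg_i^*(t+R_i(u))\ll_A X^{d+2}(\log X)^{-A}.
\]
\end{lem}

\begin{proof}
After shifting $t$ and merging factors, we may assume that $R_0=0$ and that the $R_i$ are distinct. Choose $u_0\in q\Z^d$ such that the numbers $a_i=R_i(u_0)$, $i\ge1$, are distinct and nonzero. Split $\Omega$ into $O(X^{d-1})$ progressions with step $u_0$. It suffices to prove $\delta\ll_A(\log X)^{-A}$ whenever
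\[
\Bigl|\sum_t\sum_{z\in[K]}g_0^*(t)\prod_{i=1}^kg_i^*(t+a_iz^2+b_iz+c_i)\Bigr|=\delta X^3,
\]
where $K,b_i\ll X$ and $c_i\ll X^2$. Suppose that $\delta\ge(\log X)^{-A}$. The trivial bound gives $K\gg\delta X$.

The $b_i$ are unbounded, so we move them into extra coordinates. Choose an integer $M\asymp X^2$ with $M\ge|a_i|K^2$ for all $i$, so large that all the arguments above lie in $(-M/2,M/2)$ when $|t|\le CX^2$. Let $\tilde g_i$ be $M$-periodic and equal to $g_i^*$ on $(-M/2,M/2]$. On $\Z^{k+1}$, with basis $\mathbf e_0,\dots,\mathbf e_k$, put
\begin{gather*}
\pi(x)=x_0+\sum_{i\ge1}b_ix_i,\qquad \mathbf p_i(z)=a_iz^2\mathbf e_0+z\mathbf e_i,\\
G_0=\tilde g_0(\pi)\1_{(M,2M]^{k+1}},\qquad G_i=\tilde g_i(\pi+c_i)\1_{[3M]^{k+1}} .
\end{gather*}
Then $\sum_x\E_{z\in[K]}G_0(x)\prod_iG_i(x+\mathbf p_i(z))$ has absolute value $M^k\delta X^3/K\gg\delta M^{k+1}$. Thus \eqref{eq:KKL} applies with $N=3M$.

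All the shifts in \eqref{eq:KKL} are multiples of $\mathbf e_0$. Hence, for some fixed $x_1,\dots,x_k$, the function $\varphi(x_0)=G_0(x)$ satisfies
\[
\delta^{O(1)}X^2\ll\sum_{h\in\Z^r}w(h)\sum_t\Delta_h\varphi(t)\le K^{-r}\|\varphi\|_{U^{r+1}}^{2^r}.
\]
Here $w$ is a probability distribution bounded by $K^{-2r}$, and the last step is the Cauchy--Schwarz inequality. The function $\varphi$ is a sum of at most two translates of functions $g_0\1_I$ with $I\subset[-CX^2,CX^2]$ an interval. By \eqref{eq:uniform}, the right side is $O_{A'}(\delta^{-r}X^2(\log X)^{-A'})$ for every $A'$. This is impossible for large $X$.
\end{proof}

In the next two lemmas, $g_0\in\cU$ and $g_1,\dots,g_k:\Q\to[-1,1]$ are arbitrary, with $k\ge0$. When testing nullity on a cell, we may rescale the variables and the forms and split the lattice coset. We may therefore assume that all forms are integral and that the coset is a coset of $q\Z^n$ in $\Z^n$. The constant in the definition of $g_i^*$ is taken so large that the truncation does not affect the original sum.

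\begin{lem}\label{lem:pencil}
Let $Q$ be nondegenerate in $n\ge3$ variables, let $e\ne0$ be isotropic, and put $z=B_Q(e,\cdot)$. If $c_1,\dots,c_k\in\Q^\times$, then $g_0(Q)\prod_ig_i(Q+c_iz^2)$ is null.
\end{lem}

\begin{proof}
By \eqref{eq:normal} we may write $Q=b(sz+y^2)+R(u)$ with $b\ne0$. Fix $0<\delta<1$, and put $H=\lfloor\delta X\rfloor$, $c_0=0$ and
\[
\Theta(t,z)=\E_{h\in[H]}\prod_{i=0}^kg_i^*(t+bqzh+c_iz^2).
\]
Average over the shifts $s\mapsto s+qh$. By convexity, the sum to be estimated is at most
\[
\sum_{|x|\ll X}|\Theta(Q(x),z)|+O(\delta X^n).
\]
On expanding $\Theta^2$ we meet the forms $bqzh+c_iz^2$ and $bqzh'+c_iz^2$ in $(z,h,h')$, among which $bqzh$ occurs once. Lemma \ref{lem:progression} gives
\[
\sum_{|z|\ll X}\sum_t\Theta(t,z)^2\ll_{\delta,A}X^3(\log X)^{-A}.
\]
The equation $sz+y^2=s'z+y'^2$ has $O(X^3\log^2X)$ solutions of size $O(X)$ with $z\neq0$. Indeed, $y'=\pm y$ forces $s=s'$, and otherwise $z$ divides the nonzero integer $(y'-y)(y'+y)$. For each fixed $u$, the Cauchy--Schwarz inequality therefore bounds the sum of $|\Theta(Q(x),z)|$ over $s$, $y$ and $z\ne0$ by $O_\delta(X^3/\log X)$. The terms with $z=0$ are negligible. Let $X\to\infty$ and then $\delta\to0$.
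\end{proof}

\begin{lem}\label{lem:plane}
Let $R$ be a definite binary quadratic form. Let $R_0,\dots,R_k$ be quadratic forms in $n-2$ variables, with $R_0\neq0$ and $R_i\ne R_0$ for $i\ge1$. Then $\prod_{i=0}^kg_i(R(u)+R_i(w))$ is null as a function of $(u,w)\in\Q^2\times\Q^{n-2}$.
\end{lem}

\begin{proof}
Convex sets can be approximated by finite unions of boxes, so we may sum over a product region. The sum is then $\sum_t\rho(t)\Theta(t)$, where $\rho(t)$ counts the $u$ in the region with $R(u)=t$, and
\[
\Theta(t)=\sum_w\prod_ig_i^*(t+R_i(w)).
\]
Bounding $\rho$ by a constant times the divisor function gives $\sum_t\rho(t)^2\ll X^2\log^3X$. Among the forms $R_i(w)$ and $R_i(w')$, the form $R_0(w)$ occurs once. Hence $\sum_t\Theta(t)^2\ll_AX^{2n-2}(\log X)^{-A}$ by Lemma \ref{lem:progression}. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{An entropy estimate on finite configurations}\label{sec:entropy}

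Let $S\le\Gamma\le\SL_n(\Q)$. Call $f:\Q^n\to[-1,1]$ \emph{$(\Gamma,S)$-independent} if it is $S$-invariant and $\prod_{i=1}^mf\circ\gamma_i$ is null whenever $m\ge1$ and $S\gamma_1,\dots,S\gamma_m$ are distinct cosets in $\Gamma$. We write $\cE[\zeta]$ for the class of $\zeta\in\A^n$ under a relation $\cE$.

\begin{prop}\label{prop:entropy}
Let $k\ge1$, let $T_1,\dots,T_k\le\Gamma$ satisfy $S\cap T_j=\{1\}$, and let $f$ be $(\Gamma,S)$-independent. Let $Y$ be a cell and let $Y'\supset Y$ be compact. Suppose that for each $\varepsilon>0$ there are $D\ge1$ and a hyperfinite subrelation $\cE$ of the orbit relation of $\Gamma$ such that
\begin{equation}\label{eq:classes}
|\cE[\zeta]\cap S\zeta\cap Y|\le D,\qquad
|\cE[\zeta]\cap T_j\zeta\cap Y'|\ge\varepsilon^{-1}D^{1-1/k}\quad(1\le j\le k)
\end{equation}
for all $\zeta\in Y$ outside a set of measure at most $\varepsilon$. Then
\begin{equation}\label{eq:conclusion}
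\lim_{X\to\infty}X^{-n}\sup_{f_1,\dots,f_k}\Bigl|\sum_{x\in\Q^n}\1_Y(\iota_Xx)f(x)\prod_{j=1}^kf_j(x)\Bigr|=0,
\end{equation}
where $f_j$ ranges over the $T_j$-invariant functions $\Q^n\to[-1,1]$.
\end{prop}

The exponent $1-1/k$ is essential for us, since the orbits of $S$ and $T_j$ will have about the same size. It comes from the random colouring in the following lemma.

\begin{lem}\label{lem:finite}
Let $\pi_j:\Phi\to I_j$, $0\le j\le k$, be maps of finite sets. Suppose that each fibre of $\pi_0$ has at most $D$ elements, and that each $\pi_j$ with $j\ge1$ is injective on each such fibre. For $\sigma\in[-1,1]^{I_0}$, put
\[
M(\sigma)=\max_{b_j:I_j\to[-1,1]}\Bigl|\sum_{\gamma\in\Phi}\sigma_{\pi_0\gamma}\prod_{j=1}^kb_j(\pi_j\gamma)\Bigr| .
\]
If $\sigma$ is random and $\E\prod_{i\in J}\sigma_i=0$ for every nonempty $J\subset I_0$, then
\[
\E M(\sigma)\le2^k\Bigl(D^{1-1/k}\,|\Phi|\sum_{j=1}^k|I_j|\Bigr)^{1/2}.
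\]
\end{lem}

\begin{proof}
For $|t|\le1$ we have $e^{at}\le\cosh a+t\sinh a$. Expanding a product of these bounds gives
\[
\E\exp\Bigl(\sum_ia_i\sigma_i\Bigr)\le\prod_i\cosh a_i\le\exp\Bigl(\frac12\sum_ia_i^2\Bigr)
\]
for all real $a_i$. Consequently, the maximum of $2^N$ sums $\sum_ia_i\sigma_i$, each with $\sum_ia_i^2\le v$, has expectation at most $(2vN\log2)^{1/2}$.

Put $q=\lceil D^{1/k}\rceil$. Colour the elements of the disjoint union of $I_1,\dots,I_k$ independently and uniformly with $q$ colours. For $c\in[q]^k$, let $\Phi_c$ consist of the $\gamma$ such that $\pi_j\gamma$ has colour $c_j$ for every $j\ge1$. Put
\[
N_c=\sum_{j=1}^k\#\{i\in I_j\text{ of colour }c_j\},\qquad
v_c=\sum_{i\in I_0}|\Phi_c\cap\pi_0^{-1}(i)|^2 .
\]
We always have $\sum_cN_c=q^{k-1}\sum_{j\ge1}|I_j|$. Two distinct points of one fibre of $\pi_0$ fall in the same $\Phi_c$ with probability $q^{-k}$. We can therefore fix a colouring with
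\[
\sum_cv_c\le|\Phi|(1+Dq^{-k})\le2|\Phi| .
\]

Split the sum defining $M$ according to $c$, and maximize each part separately. The part over $\Phi_c$ is affine in each of $N_c$ variables $b_j(i)$ and is odd in $b_1$. Its largest absolute value is thus a maximum of $2^{N_c}$ sums $\sum_ia_i\sigma_i$, each with $\sum_ia_i^2\le v_c$. Hence
\[
\E M\le\sum_c(2v_cN_c\log2)^{1/2}\le\Bigl(4\log2\cdot q^{k-1}|\Phi|\sum_{j\ge1}|I_j|\Bigr)^{1/2},
\]
and $q\le2D^{1/k}$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Fix $\varepsilon>0$.

\medskip
\noindent\textbf{Step 1: Tiling the cell.}
Replace $\cE$ by a sufficiently large subrelation with finite classes. Then \eqref{eq:classes} still holds on a Borel set $Y_0\subset Y$ with $\nu(Y\setminus Y_0)\le2\varepsilon$. Choose a Borel transversal for the restriction of $\cE$ to $Y'$. By freeness, almost every $\zeta$ in the transversal determines finite sets $\Phi\subset\Phi'\subset\Gamma$ with
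\[
\cE[\zeta]\cap Y_0=\Phi\zeta,\qquad\cE[\zeta]\cap Y'=\Phi'\zeta .
\]
Partition the transversal into countably many sets $A_\alpha$ on which this pair has a constant value $(\Phi_\alpha,\Phi'_\alpha)$. Then
\[
\1_{Y_0}=\sum_\alpha\sum_{\gamma\in\Phi_\alpha}\1_{\gamma A_\alpha}\ \text{ a.e.},\qquad
\sum_\alpha\nu(A_\alpha)|\Phi'_\alpha|=\nu(Y').
\]
By \eqref{eq:classes}, each coset $S\gamma$ contains at most $D$ elements of $\Phi_\alpha$, and at most $\varepsilon D^{1/k-1}|\Phi'_\alpha|$ cosets $T_j\gamma$ meet $\Phi_\alpha$.

Keep finitely many $\alpha$, and approximate each $A_\alpha$ by a set $C_\alpha$ of positive measure whose indicator is a step function. We can arrange that
\begin{equation}\label{eq:tiling}
\int\Bigl|\1_Y-\sum_\alpha\sum_{\gamma\in\Phi_\alpha}\1_{\gamma C_\alpha}\Bigr|\,d\nu\le3\varepsilon,\qquad
\sum_\alpha\nu(C_\alpha)|\Phi'_\alpha|\le\nu(Y')+1 .
\end{equation}
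None of these choices depends on $X$.

\medskip
\noindent\textbf{Step 2: Returning to lattice points.}
The integrand in \eqref{eq:tiling} is a step function. By \eqref{eq:count}, the absolute value in \eqref{eq:conclusion} is at most
\[
(3\varepsilon+o(1))X^n+\sum_\alpha\ \sum_{x:\,\iota_Xx\in C_\alpha}\Bigl|\sum_{\gamma\in\Phi_\alpha}f(\gamma x)\prod_jf_j(\gamma x)\Bigr|,
\]
uniformly in the $f_j$. On $\Phi_\alpha$ put $\pi_0\gamma=S\gamma$ and $\pi_j\gamma=T_j\gamma$, and let $I_j$ be the image of $\pi_j$. The injectivity required in Lemma \ref{lem:finite} follows from $S\cap T_j=\{1\}$. The innermost absolute value is at most $M(\sigma(x))$, where $\sigma(x)_{S\gamma}=f(\gamma x)$.

Let $x$ be uniformly distributed subject to $\iota_Xx\in C_\alpha$. Since $f$ is $(\Gamma,S)$-independent, every weak limit of the law of $\sigma(x)$ satisfies the moment hypothesis of Lemma \ref{lem:finite}. As $M$ is continuous,
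\[
\limsup_{X\to\infty}\E M(\sigma(x))\le2^k(k\varepsilon)^{1/2}|\Phi'_\alpha| .
\]
The upper limit in \eqref{eq:conclusion} is therefore at most $3\varepsilon+2^k(k\varepsilon)^{1/2}(\nu(Y')+1)$. Let $\varepsilon\to0$.
\end{proof}

\section{Constructing the configurations}\label{sec:config}

The next proposition is the only consequence of Sections \ref{sec:entropy} and \ref{sec:config} that is used later.

\begin{prop}\label{prop:transfer}
Let $S,T_1,\dots,T_k\le\Gamma\le\SL_n(\Q)$ satisfy $S\cap T_j=\{1\}$. Assume one of the following.
\begin{enumerate}
\item[(i)] $\Gamma$ is solvable or of the form $G_W$; $S$ is an Eichler group or an imaginary torus; and each $T_j$ is a transvection group or a nonsplit torus.
\item[(ii)] $S$ is an Eichler group with linear form $z$; $\Gamma$ is solvable and preserves $z$; and each $T_j$ is an Eichler group or a split torus.
\end{enumerate}
If $f$ is $(\Gamma,S)$-independent, then \eqref{eq:conclusion} holds for every cell $Y$.
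\end{prop}

Let $\cP_P$ be the set of primes up to $P$, and put $L=\log\log P$. For a linear form $z$ and $\zeta\in\A^n$, put
\[
\cP_P(z,\zeta)=\cP_P\cup\{p:z(\zeta_p)\in\Z_p^\times\}.
\]
Write $N_T(\zeta,\cP,Y)=\#\{\gamma\in T(\cP):\gamma\zeta\in Y\}$. A statement holds \emph{typically} on $Y$ if it fails on a subset whose measure tends to zero as $P\to\infty$.

\begin{lem}\label{lem:orbits}
Let $Y$ be a cell and let $T$ be a group of one of the four kinds. There is a compact $Y'\supset Y$ such that, for every $\eta>0$, the following hold typically on $Y$.
\begin{enumerate}
\item[(a)] If $T$ is not a split torus, then $N_T(\zeta,\cP_P,Y')\ge2^{(1-\eta)L}$.
\item[(b)] If $T$ is an imaginary torus, then $N_T(\zeta,\cP_P,Y)\le2^{(1+\eta)L}$.
\item[(c)] If $T$ is an Eichler group with linear form $z$, then $N_T(\zeta,\cP_P(z,\zeta),Y)\le2^{(1+\eta)L}$.
\item[(d)] If $T$ is a split torus preserving a linear form $z\neq0$, then $N_T(\zeta,\cP_P(z,\zeta),Y')=\infty$.
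\end{enumerate}
\end{lem}

\begin{proof}
A fixed rational change of coordinates does not alter $T(\cP)$ once $\cP$ contains enough small primes. So we may put $T$ in its standard form and, after scaling and enlarging $Y$, take $Y=[-B,B]^n\times\widehat\Z^n$. For a nonsplit torus, identify $\Z^2$ with the ring of integers $\mathcal O$ of $K$.

For random $\zeta\in Y$, the components $\zeta_p$ are independent. We use two consequences. First, if events at the primes $p\le P$ have total probability $L+O(1)$, then typically $(1+o(1))L$ of them occur, by Chebyshev's inequality. Second, events of probability $O(p^{-2})$ almost surely occur for only finitely many $p$. Below, $C(\zeta)$ is finite almost everywhere and independent of $P$.

\medskip
\noindent\emph{Transvection groups.} Let $d$ be the product of the primes $p\le P$ dividing $z$. The values $\tau=i/d$ with $0\le i<d$ keep $\zeta$ in $[-2B,2B]^n\times\widehat\Z^n$. Typically $d\ge2^{(1-\eta)L}$, which gives (a).

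\medskip
\noindent\emph{Eichler groups.} The image of $\zeta$ is integral at $p$ exactly when
\begin{equation}\label{eq:integral}
\tau z\in\Z_p,\qquad\tau(2y+\tau z)\in\Z_p .
\end{equation}
Typically there are $(1+o(1))L$ odd primes $p\le P$ with $v_p(z)=1$ and $p\nmid y$. For each subset of them, take the rational $\tau\in[0,1)$ that lies in $-2y/z+\Z_p$ for $p$ in the subset, and in $\Z_p$ for every other prime. These $\tau$ are distinct and satisfy \eqref{eq:integral}. This gives (a).

For (c), note that $\tau\in\Z_p$ unless $p\le P$ and $p\mid z$. For $p\nmid z$ this follows from \eqref{eq:integral}, and the other primes $p>P$ lie outside $\cP_P(z,\zeta)$. If $v_p(z)=1$, then $h=\tau z$ satisfies $h(2y+h)\equiv0\pmod p$, which leaves at most two classes for $\tau$ modulo $\Z_p$. If $v_p(z)\ge2$, there are at most $p^{v_p(z)}$ classes. The real condition gives $|\tau|\le2B/|z_\infty|$. The count is therefore at most $C(\zeta)2^{\#\{p\le P:\,p\mid z\}}$.

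\medskip
\noindent\emph{Nonsplit tori.} The sum of $2/p$ over the primes $p\le P$ that split in $K$ is $L+O(1)$. So typically there are $(1+o(1))L$ split primes $p\le P$ for which exactly one prime $\mathfrak p$ above $p$ divides $\xi$. Let $\mathfrak a$ be the product of any subset of these $\mathfrak p$. From a fixed finite set of integral ideals, choose $\mathfrak c$ such that $\mathfrak{ac}=(a)$ is principal. Multiply $\bar a/a$ by a unit of norm one to obtain an element $t$ whose archimedean absolute values are $O_K(1)$. Then $t\xi\in\mathfrak c^{-1}\widehat{\mathcal O}$, so the image of $\zeta$ lies in a fixed compact set. Also $t\in T(\cP_P)$ for large $P$. The pair $(t,\mathfrak c)$ determines $\mathfrak a$, and (a) follows.

For (b), any $t$ that is counted is a unit except above split primes $p\le P$. There it satisfies
\[
-v_{\mathfrak p}(\xi)\le v_{\mathfrak p}(t)=-v_{\bar{\mathfrak p}}(t)\le v_{\bar{\mathfrak p}}(\xi).
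\]
Since $\mathcal O$ has at most six units, the count is at most
\[
6\prod_{p\le P\text{ split}}\bigl(1+v_p(\xi\bar\xi)\bigr)\le C(\zeta)\,2^{\#\{p\le P\text{ split}:\,p\mid\xi\bar\xi\}} .
\]

\medskip
\noindent\emph{Split tori.} Here we need pairs of close divisors, as in the much deeper problem solved in \cite{MT}. Let $Z$ be large. Let $m$ be the product of the primes $p\le Z$ dividing exactly one of $\xi_1,\xi_2$, and let $d$ be the product of those among them that divide $\xi_1$. Given $m$, the number $d$ is a uniformly random divisor of $m$.

With probability $1-o(1)$ as $Z\to\infty$, the number $m$ has at least $1.9\log\log Z$ prime factors, and hence at least $(\log Z)^{1.3}$ divisors. Since $\E\log m\ll\log Z$, we also have $\log m\le(\log Z)^{1.1}$ with probability $1-o(1)$. The divisors then occupy $O((\log Z)^{1.1})$ dyadic intervals. For any fixed $J$, it follows that with probability $1-o(1)$ the dyadic interval containing $d$ contains at least $J$ divisors $d'$ of $m$. Each $t=d'/d$ lies in $[1/2,2]$ and satisfies $t\xi_1,\,t^{-1}\xi_2\in\widehat\Z$.

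Thus almost surely there are infinitely many $t$, composed of primes dividing $\xi_1\xi_2$, that send $\zeta$ into $[-2B,2B]^n\times\widehat\Z^n$. The forms $z,\xi_1,\xi_2$ are linearly independent. So the probability that some $p>P$ divides both $z$ and $\xi_1\xi_2$ is $O(1/P)$. Outside that event, all these $t$ belong to $T(\cP_P(z,\zeta))$. This proves (d).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
If $k=0$, the claim is part of the definition of independence. Let $k\geq1$.

In case (i), let $\cE$ be the orbit relation of $\Gamma(\cP_P)$. It is hyperfinite by solvability or by Lemma \ref{lem:hyperfinite}. In case (ii), the set $\cP_P(z,\zeta)$ is constant on $\Gamma$-orbits. We may therefore define $\cE$ by $\cE[\zeta]=\Gamma(\cP_P(z,\zeta))\zeta$. This relation is hyperfinite because $\Gamma$ is solvable.

Let $Y'$ be the union of the compact sets given by Lemma \ref{lem:orbits}. Take $\eta=1/(2k)$ and $D=2^{(1+\eta)L}$. Since $(1+\eta)(1-1/k)<1-\eta$, that lemma gives \eqref{eq:classes} for any $\varepsilon>0$ once $P$ is large. Proposition \ref{prop:entropy} applies.
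\end{proof}

\section{A common zero forces the correlation to vanish}\label{sec:contact}

Let $Q$ be nondegenerate in $n\ge3$ variables, let $e\ne0$ be isotropic, and put $z=B_Q(e,\cdot)$. Consider the families
\begin{align*}
\cF_1&=\{Q'\text{ nondegenerate}:Q'(e)=0\},\\
\cF_2&=\{Q'\text{ nondegenerate}:B_{Q'}(e,\cdot)=z\},\\
\cF_3&=\{Q+z\ell:\ell\text{ linear},\ \ell(e)=0\},\\
\cF_4&=\{Q+cz^2:c\in\Q\}.
\end{align*}
The form $Q+z\ell$ is the composition of $Q$ with $x\mapsto x+\ell(x)e$, so it has the same determinant as $Q$. Thus $\cF_4\subset\cF_3\subset\cF_2\subset\cF_1$.

\begin{prop}\label{prop:contact}
Let $1\le i\le4$. Let $Q_1,\dots,Q_k$ be nonzero multiples of members of $\cF_i$, none of them proportional to a form $Q+cz^2$ with $c\ge0$. If $g_0\in\cU$ and $g_j:\Q\to[-1,1]$, then $g_0(Q)\prod_jg_j(Q_j)$ is null.
\end{prop}

\begin{proof}
The case $i=4$ is Lemma \ref{lem:pencil}. Let $i\le3$, and assume the result for $i+1$ and all $k$.

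Write $B_j=B_{Q_j}$. Whenever $B_j(e,\cdot)$ is proportional to $z$, rescale $Q_j$ so that $B_j(e,\cdot)=z$. Then every $Q_j$ lies in $\cF_i$. Let $J$ be the set of $j$ with $Q_j\in\cF_4$, so that $Q_j=Q+c_jz^2$ with $c_j<0$ for $j\in J$. Put
\[
f=g_0(Q)\prod_{j\in J}g_j(Q+c_jz^2).
\]

\medskip
\noindent\textbf{Step 1: The groups.}
Choose $v\in\ker z$ with $Q(v)\ne0$ such that, for every $j\notin J$,
\begin{itemize}
\item $B_j(e,v)\ne0$ if $Q_j\notin\cF_2$;
\item $Q_j(v)\ne0$ and $B_j(v,\cdot)\ne B_Q(v,\cdot)$ if $Q_j\in\cF_2$.
\end{itemize}
Each condition excludes a proper subvariety of $\ker z$. Indeed, in the first case $B_j(e,\cdot)$ is not proportional to $z$. A form of rank at least three does not vanish on a hyperplane. Finally, if the radical of $Q_j-Q$ contained $\ker z$, then $j$ would lie in $J$.

Put $V=\Q e+\Q v$ and $S=\{E_Q(\tau):\tau\in\Q\}$, and define
\begin{align*}
\Gamma_1&=\{\gamma\in\SL_n(\Q):(\gamma-1)\Q^n\subset V,\ \gamma e\in\Q e\},\\
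\Gamma_2&=\{x\mapsto x+\tau z(x)v+\ell(x)e:\ \tau\in\Q,\ \ell(e)=0\},\\
\Gamma_3&=\{x\mapsto E_Q(\tau)x+cz(x)e:\ \tau,c\in\Q\}.
\end{align*}
These are groups, with $S\subset\Gamma_3\subset\Gamma_2\subset\Gamma_1$. They are triangular in a basis beginning with $e,v$, and hence solvable. They preserve $z$ because $V\subset\ker z$.

For $\gamma\in\Gamma_i$ and $c\in\Q$, the form $Q\circ\gamma+cz^2$ is a nonzero multiple of a member of $\cF_{i+1}$. For $i=2,3$ this follows by expansion. For $i=1$, write $\gamma e=te$ and note that $B_Q(\gamma e,\gamma x)=tz(x)$. In each case $Q\circ\gamma+cz^2=(Q+cz^2)\circ\gamma$ has the same determinant as $Q$.

\medskip
\noindent\textbf{Step 2: Symmetries of the other factors.}
Let $j\notin J$. If $Q_j\notin\cF_2$, then $i=1$ and $V$ is a hyperbolic plane for $Q_j$. Let $T_j$ be the rotation group of $(Q_j,V)$. This split torus preserves the isotropic line $\Q e$, so it lies in $\Gamma_1$. It meets $S$ trivially.

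If $Q_j\in\cF_2$, let $T_j=\{E_{Q_j}(\tau)\}$, formed with the same $e$ and $v$. By \eqref{eq:eichler}, $T_j\subset\Gamma_2$. If moreover $Q_j=Q+z\ell_j\in\cF_3$, then
\[
E_{Q_j}(\tau)x=E_Q(\tau)x-\tau\ell_j(v)z(x)e,
\]
so $T_j\subset\Gamma_3$. Suppose that $E_{Q_j}(\tau)=E_Q(\tau')$ with $\tau\ne0$. Reduction modulo $e$ gives $\tau'=\tau$, and hence
\[
B_j(v,\cdot)-B_Q(v,\cdot)+\tau\bigl(Q_j(v)-Q(v)\bigr)z=0 .
\]
Evaluating at $v$ gives $Q_j(v)=Q(v)$. Then $B_j(v,\cdot)=B_Q(v,\cdot)$, contrary to the choice of $v$.

In all cases, therefore, $T_j\subset\Gamma_i$ preserves $Q_j$ and meets $S$ trivially. By Proposition \ref{prop:transfer}(ii), it remains to show that $f$ is $(\Gamma_i,S)$-independent.

\medskip
\noindent\textbf{Step 3: Independence.}
The function $f$ is $S$-invariant. Let $\gamma_1,\dots,\gamma_m\in\Gamma_i$ lie in distinct cosets. By Lemma \ref{lem:eichler}, the forms $Q\circ\gamma_a$ are distinct. Number them so that none equals $Q\circ\gamma_1+cz^2$ with $c>0$. After composing with $\gamma_1^{-1}$, we may assume that $\gamma_1=1$.

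The product $\prod_af\circ\gamma_a$ consists of $g_0(Q)$ and of bounded functions of forms $Q\circ\gamma_a+cz^2$, where $c\le0$ and $(a,c)\neq(1,0)$. Suppose that one of these forms equals $\alpha(Q+c'z^2)$ with $c'\ge0$. Comparing determinants gives $\alpha^n=1$. Evaluating at $v$ gives $\alpha\geq0$, since $\gamma_av\in V$ and the values of $Q$ on $V$ are $Q(v)$ times squares. Thus $\alpha=1$ and
\[
Q\circ\gamma_a=Q+(c'-c)z^2,\qquad c'-c\ge0 .
\]
Our numbering forces $c=c'=0$ and $a=1$, a contradiction. So the case $i+1$ applies, and the product is null.
\end{proof}

\section{Completion}\label{sec:completion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Extend $g$ by zero to a member of $\cU$. Extend each $f_j$ to $\Q^n$ as a function of $Q_j$, or as a function invariant under translation by $\Q r_j$. A function of a degenerate form is of the second kind, so we may assume that every $Q_j$ is nondegenerate.

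Rescale $Q_0$, dilating $g$ accordingly, so that it is positive definite on some plane. If $n=3$, rescale it to be equivalent to $sz+y^2$. By Meyer's theorem, either $Q_0$ is isotropic, or $n\ge6$ and $Q_0$ is positive definite.

We use the following notation twice. Given a nondegenerate reference form $Q$ and another nondegenerate form $Q_j$, define $A_j\in\GL_n(\Q)$ by
\[
B_{Q_j}(A_jx,x')=B_Q(x,x').
\]
If $W$ is the $Q$-orthogonal complement of a subspace $V$, then the $Q_j$-orthogonal complement of $W$ is $A_jV$. If $Q_j$ is not proportional to $Q$, then $A_j$ is not scalar and $Q_j\circ A_j$ is not proportional to $Q$.

\medskip
\noindent\textbf{Step 1: Reduction to translates of $Q_0$.}
Take $Q_0$ as the reference form. We choose a plane $V_0=\Q v_1+\Q v_2$ such that $Q_0$ is positive definite on $V_0$ and, for each $Q_j$,
\[
A_jV_0\ne V_0,\qquad Q_j\text{ is anisotropic on }A_jV_0 .
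\]
Positive definiteness holds on a nonempty open cone of pairs $(v_1,v_2)$. The condition $A_jV_0\neq V_0$ holds off a proper subvariety, since $n\ge3$. The last condition says that the discriminant of $Q_j\circ A_j$ in the basis $v_1,v_2$ is not a square. For generic fixed $v_1$, this discriminant is a quadratic form in $v_2$ of rank $n-1\ge2$, so it is not the square of a polynomial. Hilbert's theorem shows that $V_0$ exists.

Put $W_0=V_0^\perp$. The stabilizer $S$ of $Q_0$ in $G_{W_0}$ is the rotation group of $(Q_0,V_0)$, an imaginary torus. For a factor of the first kind, let $T_j\subset G_{W_0}$ be the rotation group of $(Q_j,A_jV_0)$. It is a nonsplit torus, and it meets $S$ trivially because $A_jV_0\ne V_0$. For a factor of the second kind, choose a linear form $\ell\neq0$ vanishing on $W_0+\Q r_j$, and let $T_j\subset G_{W_0}$ be the transvection group $x\mapsto x+\tau\ell(x)r_j$.

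By Proposition \ref{prop:transfer}(i), the theorem follows once $g(Q_0)$ is shown to be $(G_{W_0},S)$-independent. So let $\mathcal Q$ be a finite nonempty set of forms $Q_0\circ\gamma$ with $\gamma\in G_{W_0}$. We must prove that
\begin{equation}\label{eq:goal}
\prod_{Q'\in\mathcal Q}g(Q')\quad\text{is null.}
\end{equation}
These forms have the same nonzero restriction to $W_0$, so they are pairwise non-proportional. We shall single out one member $Q$ of $\mathcal Q$ as the new reference form. From now on, $Q_j$ denotes the other members.

\medskip
\noindent\textbf{Step 2: The isotropic case.}
We claim that there are $Q\in\mathcal Q$, a $Q$-isotropic vector $e\ne0$ and $v\in e^\perp$ with $Q(v)\ne0$ such that
\begin{equation}\label{eq:anisotropic}
\text{each $Q_j$ is anisotropic on $A_jV$, where }V=\Q e+\Q v .
\end{equation}

Suppose first that $n\ge4$, and take any $Q$. Its rational zeros are Zariski dense in the irreducible cone $Q=0$. So we can choose $e$ with $Q_j(e)\ne0$ and $Q_j(A_je)\ne0$ for all $j$. The space $A_je^\perp$ is the $Q_j$-orthogonal complement of $e$. Hence $Q_j\circ A_j$ is nondegenerate on $e^\perp$, and it does not vanish at $e\in e^\perp$. Its discriminant in the basis $e,v$ is therefore a quadratic form in $v\in e^\perp$ of rank $n-2\ge2$. Hilbert's theorem gives \eqref{eq:anisotropic}.

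Now suppose that $n=3$. Then $W_0=\Q w$, and all members of $\mathcal Q$ take the same negative value at $w$. Choose $Q\in\mathcal Q$ for which $\{x\in\R^3:Q(x)<0\}$ is minimal under inclusion. In coordinates with $Q=sz+y^2$, put $e(t)=(-t^2,t,1)$.

No $Q_j(e(t))$ is a square in $\Q[t]$. Otherwise it would equal $\ell(e(t))^2$ for a linear form $\ell$, and then $Q_j=\alpha Q+\ell^2$ for some $\alpha$. Evaluating at $w$ gives $\alpha>0$. Thus $\{Q_j<0\}\subset\{Q<0\}$, and by minimality these sets coincide. So do their boundaries, which forces $\ell=0$. This contradicts non-proportionality.

By Hilbert's theorem there is $e=e(t)$ such that no $Q_j(e)$ is a square. Take any $v\in e^\perp\setminus\Q e$. Then $V=e^\perp$, and $A_jV$ is the $Q_j$-orthogonal complement of $e$. Since $Q_j$ is equivalent to $sz+y^2$, the discriminant of that plane is $Q_j(e)$ up to squares. This proves \eqref{eq:anisotropic} for $n=3$.

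For any $n\geq3$, put $W=V^\perp$, so that $e\in W$. By Lemma \ref{lem:eichler}, the stabilizer $S$ of $Q$ in $G_W$ is an Eichler group. By \eqref{eq:anisotropic}, the rotation group of $(Q_j,A_jV)$ is a nonsplit torus in $G_W$. Proposition \ref{prop:transfer}(i) reduces \eqref{eq:goal} to the nullity of
\[
\prod_{a=1}^mg(Q\circ\gamma_a),
\]
where $\gamma_a\in G_W$ and the forms $Q\circ\gamma_a$ are distinct.

These forms all vanish at $e$, and they are pairwise non-proportional. For $n=3$, a factor of proportionality would have cube $1$, by comparison of determinants. For $n\ge4$, the forms have the same nonzero restriction to $W$. Put $Q'=Q\circ\gamma_1$ and $z'=B_{Q'}(e,\cdot)$. Let $c$ be the largest number for which $Q'+cz'^2$ is proportional to one of the forms. Proposition \ref{prop:contact} with $i=1$, applied to the form $Q'+cz'^2$ and a dilate of $g$, shows that the product is null.

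\medskip
\noindent\textbf{Step 3: The definite case.}
Here $\dim W_0\ge4$. Let $\mathcal R$ be the vector space of quadratic forms whose radical contains $W_0$, ordered lexicographically in some basis. Choose $Q\in\mathcal Q$ such that no member of $\mathcal Q$ equals $Q+R$ with $R\in\mathcal R$ and $R>0$. Let $J$ be the set of $j$ with $Q_j-Q\in\mathcal R$, and put
\[
f=g(Q)\prod_{j\in J}g(Q_j).
\]
Choose a plane $V\subset W_0$ that lies in none of the radicals of $Q_j-Q$, $j\notin J$. Put $U=W_0\cap V^\perp$, so that $\dim U\ge2$, and define
\[
\Gamma=\{\gamma\in\SL_n(\Q):(\gamma-1)\Q^n\subset V,\ \gamma|_V\in\SO(Q|_V),\ \gamma|_U=1\}.
\]
This group is metabelian and fixes every form in $\mathcal R$. The stabilizer $S$ of $Q$ in $\Gamma$ is the rotation group of $(Q,V)$, an imaginary torus, and $f$ is $S$-invariant.

For $j\notin J$, let $T_j$ be the rotation group of $(Q_j,V)$. It lies in $\Gamma$ because $Q_j=Q$ on $W_0$. If $S\cap T_j$ were nontrivial, then $V$ would have the same orthogonal complement for $Q$ and $Q_j$. As these forms agree on $V$, the plane $V$ would lie in the radical of $Q_j-Q$. Hence $S\cap T_j=\{1\}$. By Proposition \ref{prop:transfer}(i), it suffices to show that $f$ is $(\Gamma,S)$-independent.

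Let $\gamma_1,\dots,\gamma_m$ lie in distinct cosets. Number them so that no $Q\circ\gamma_a$ equals $Q\circ\gamma_1+R$ with $R>0$ in $\mathcal R$. The product $\prod_af\circ\gamma_a$ involves only forms $Q\circ\gamma_a+R$ with $R\le0$ in $\mathcal R$. Among these, $Q\circ\gamma_1$ occurs exactly once. For $u\in U$ and $\gamma\in\Gamma$ we have
\[
B_Q(\gamma u,\gamma x)=B_Q(u,\gamma x)=B_Q(u,x).
\]
So each of these forms differs from $Q$ by a form whose radical contains $U$. Take a plane $U'\subset U$ and split $\Q^n=U'\oplus U'^\perp$. All the forms then have the common definite summand $Q|_{U'}$. The complementary summand of $Q\circ\gamma_1$ is nonzero and differs from the others. Lemma \ref{lem:plane} shows that the product is null.

This proves \eqref{eq:goal} in both cases, and with it Theorems \ref{thm:main} and \ref{thm:chowla}.
\end{proof}

\begin{thebibliography}{MTW24}

\bibitem[Ber87]{Ber} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

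\bibitem[Cho65]{Cho} S. Chowla, \emph{The Riemann hypothesis and Hilbert's tenth problem}, Gordon and Breach, 1965.

\bibitem[CFW81]{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.

\bibitem[DS24]{DS} K. Destagnol and E. Sofos, \emph{Averages of arithmetic functions over polynomials in many variables}, arXiv:2409.18116.

\bibitem[FH17]{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.

\bibitem[GT10]{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem[GT12]{GT12} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

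\bibitem[GTZ12]{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem[Hel]{Hel} H. A. Helfgott, \emph{The parity problem for reducible cubic forms}, J. London Math. Soc. \textbf{73} (2006), 415--435; \emph{The parity problem for irreducible cubic forms}, arXiv:math/0501177.

\bibitem[HLO26]{HLO} Q. Huo, Z. Lian and K. Ouyang, \emph{Odd order cases of Chowla's averages over arbitrary rectangles}, arXiv:2610.12869.

\bibitem[KKL24]{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem[Len23]{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem[LSS24]{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

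\bibitem[MT84]{MT} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. \textbf{76} (1984), 121--128.

\bibitem[MTW24]{MTW} L. Matthiesen, J. Ter\"av\"ainen and M. Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

\bibitem[Ope26]{OAI} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026, github.com/openai/math.

\bibitem[OW80]{OW} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions. I: The Rohlin lemma}, Bull. Amer. Math. Soc. \textbf{2} (1980), 161--164.

\bibitem[RM18]{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem[Sar]{Sar} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study.

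\bibitem[Ser08]{Ser} J.-P. Serre, \emph{Topics in Galois theory}, second edition, A K Peters, 2008.

\bibitem[Sun23]{Sun} W. Sun, \emph{Sarnak's conjecture for nilsequences on arbitrary number fields and applications}, Adv. Math. \textbf{415} (2023).

\bibitem[Tao12]{Tao12} T. Tao, \emph{The Chowla conjecture and the Sarnak conjecture}, blog post, 2012.

\bibitem[Tao16]{Tao16} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem[TT18]{TT18} T. Tao and J. Ter\"av\"ainen, \emph{Odd order cases of the logarithmically averaged Chowla conjecture}, J. Th\'eor. Nombres Bordeaux \textbf{30} (2018), 997--1015.

\bibitem[WY26]{WY} B. Wang and D. Yang, \emph{Dynamical Chowla conjecture for polynomials of several variables}, arXiv:2610.34912.

\bibitem[Zim84]{Zim} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

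\end{thebibliography}

\end{document}
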